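# The Average Number of Pivots of the Self-Dual Simplex Method: an Angle-Sum Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1983 Smale studied the expected number $\rho(m,n)$ of pivots made by Dantzig's self-dual simplex method on a Gaussian linear program with $m$ constraints and $n$ variables. The bounds of Smale and of Megiddo are not polynomial when both dimensions grow, and the known quadratic bounds concern a different, lexicographic, method. We prove that $\rho(m,n)=\Theta(\min(m,n)^{3/2})$ for all $m$ and $n$, and we find the leading constant for every limiting ratio $m/n$. The method is therefore polynomial on average and faster than its lexicographic variant, but it is not linear. The proof splits each pivot probability into a combinatorial, an internal and an external factor, as in the Grassmann angle analysis of $\ell_1$ minimization. A product formula then combines the three factors exactly.

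## I. Introduction

The simplex method is slow in the worst case and fast on typical inputs. Average-case analysis was developed to explain this gap, and one of its founding problems is due to Smale [11]. Consider the program
$$\max\ c^Tx\quad\text{subject to}\quad Ax\le b,\ \ x\ge0, \tag{1}$$
where $A$ is $m\times n$ and all entries of $A,b,c$ are independent $N(0,1)$ variables. The problem is to determine how many pivots Dantzig's self-dual method [6] makes on average.

### A. The Self-Dual Method on Random Data

Let $\mathbf 1$ be the all-ones vector. The method replaces $b$ by $b+\mu\mathbf 1$ and $c$ by $c-\mu\mathbf 1$, so that $x=0$ is optimal for large $\mu$. It then decreases $\mu$ and pivots whenever the current basis ceases to be optimal. It stops at $\mu=0$, or earlier with a certificate that (1) or its dual is infeasible. This is Lemke's algorithm with covering vector $\mathbf 1$.

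Let $N$ be the number of pivots and $\rho(m,n)=\mathbb EN$. Multiplying $A$, or the pair $(b,c)$, by a positive scalar does not change $N$. The Gaussian model thus gives the same $\rho$ as Smale's spherically symmetric model.

Smale proved that $\rho(m,n)$ is at most polylogarithmic in $n$ for fixed $m$. Megiddo [10] improved this to a bound depending only on $\min(m,n)$. Neither bound is polynomial in $m$. Adler and Megiddo [2], Todd [13], and Adler, Karp and Shamir [1] obtained $O(\min(m,n)^2)$ for a lexicographic method, in which $\mathbf 1$ is replaced by $(\epsilon,\epsilon^2,\dots)$. The quadratic order is sharp for that method [2]. To our knowledge, it has remained open whether the original method is polynomial on average, and whether it is linear, as the heuristic estimate $(m+n)/2$ suggests (see [14]).

### B. The Order of Growth

We answer both questions.

**Theorem 1.** *There are absolute constants $K_0,K_1>0$ such that, for all $m,n\ge1$,*
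$$K_0\min(m,n)^{3/2}\le\rho(m,n)\le K_1\min(m,n)^{3/2}.$$
*Moreover, if $m\to\infty$ and $m/n\to\delta\in[0,1]$, then $\rho(m,n)/m^{3/2}\to\Psi(\delta)$, where $\Psi(\delta)\in(0,\infty)$ is the one-dimensional integral (14).*

We know of no earlier subquadratic bound in this model for a simplex method that is not given a feasible starting basis. The quadratic upper bounds above do hold for a wider, sign-invariant, class of distributions.

Our starting point is the framework of Xu and Hassibi [16], which builds on Donoho [7] and on Vershik and Sporyshev. There, the probability that a random subspace meets a cone is a sum over faces of a combinatorial factor, an internal angle and an external angle. The external angle involves a power of a Gaussian distribution function. The internal angle is the value of a probability density, estimated by exponentially tilting half-normal variables.

A pivot occurs when a ray meets a wall of a complementary cone, and we decompose its probability in the same way. Comparing the exponents of the three factors, as in [16], cannot give a polynomial order. We instead perform the tilting exactly, using a classical product formula for parabolic cylinder functions.

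Vershik and Sporyshev [15] already applied Grassmann angles to the simplex method, with the number of constraints fixed. Haimovich [9] proved a linear bound for a parametric path whose starting vertex is given. Borgwardt [4] proved polynomial bounds for the shadow vertex method on programs with a known feasible point. The power $3/2$ appears in his asymptotics for Gaussian constraints, where their number tends to infinity in fixed dimension. Smoothed analysis [12], [3] treats more general inputs, with other algorithms and larger exponents. These results do not estimate $\rho(m,n)$.

Section II reduces pivots to breakpoints, and Section III gives exact formulas for their expected number. Section IV proves the upper bound. Section V derives the limit and the lower bound, Section VI gives numerical values, and Section VII concludes. Three lemmas are proved in the Appendix.

Throughout, $\varphi$ is the standard Gaussian density in the appropriate dimension, $\Phi$ is the normal distribution function, $Q=1-\Phi$, and $\lambda=\varphi/Q$. Recall that $\lambda(a)\asymp1+a$ for $a\ge0$. The sign $\lesssim$ hides absolute constants, and $K$ denotes an absolute exponent that may change from line to line.

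## II. The Breakpoint Characterization

A *basis* of size $k$ is a set $I$ of $k$ rows together with a set $J$ of $k$ columns. Put $B=A_{IJ}$. The basis has $m+n$ *basic variables*, all affine in $\mu$. They are the coordinates of
$$x=B^{-1}(b_I+\mu\mathbf 1),\qquad y=B^{-T}(c_J-\mu\mathbf 1),$$
the primal slacks $b_i+\mu-A_{iJ}x$ for $i\notin I$, and the dual slacks $A_{Ij}^Ty-c_j+\mu$ for $j\notin J$. The basis is optimal when all of them are nonnegative.

A *breakpoint* is a basis together with a value $\mu>0$ at which one basic variable vanishes and the others are positive.

**Lemma 1.** *Almost surely, the number of breakpoints is $2N$ or $2N+1$.*

*Proof.* Fix a basis. The slopes of its variables are nonzero rational functions of $A$. Given $A$, their values at $\mu=0$ are an invertible linear image of $(b,c)$. So their roots are almost surely distinct and nonzero. The set of $\mu>0$ where the basis is optimal is therefore empty or a nondegenerate interval.

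In the interior of this interval all basic variables are positive. By complementary slackness the optimal primal-dual pair is then unique, and its supports determine the basis. Hence different intervals have disjoint interiors.

At a positive left endpoint, the method either pivots to another basis optimal there, or certifies that no smaller $\mu$ admits an optimum. It thus visits all the intervals in order, and there are $N+1$ of them. Each has two endpoints in $(0,\infty)$, except that the first is unbounded and the last may reach $0$. ∎

Let $\sigma_k$ and $\zeta_k$ be the expected numbers of breakpoints of size $k$ at which a primal slack, respectively a coordinate of $x$, vanishes. Let $\sigma_k^*$ and $\zeta_k^*$ be the corresponding numbers for dual slacks and for $y$. The map $(A,b,c)\mapsto(-A^T,-c,-b)$ exchanges the primal and dual variables. In particular, $\rho(m,n)=\rho(n,m)$.

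Clearly $\sigma_0,\sigma_0^*\le1$. A breakpoint counted by $\zeta_1$ has $x=0$ and $\mu=-\min_ib_i$, so $\zeta_1\le2$, and likewise $\zeta_1^*\le2$. Therefore
$$2\rho(m,n)=\sum_{k\ge1}(\sigma_k+\sigma_k^*)+\sum_{k\ge2}(\zeta_k+\zeta_k^*)+O(1). \tag{2}$$

## III. The Angle Framework for Counting Breakpoints

Fix a basis of size $k\ge1$. For nonzero $x,y\ge0$ write $x=\hat x\tan\theta_1$ and $y=\hat y\tan\theta_2$, where $\hat x,\hat y$ are unit vectors. Put $C_i=\cos\theta_i$, $S_i=\sin\theta_i$, and
$$a_i=\mu C_i,\qquad\kappa=S_1S_2,\qquad\omega=1-\kappa^2,\qquad\Delta=C_1^2S_2^2+S_1^2C_2^2,$$
$$u_1=\mathbf 1^T\hat y/\sqrt k,\qquad u_2=\mathbf 1^T\hat x/\sqrt k,\qquad U_i=\sqrt k\,a_iu_i .$$
Note that $k^{-1/2}\le u_i\le1$.

Since $\kappa^2=(1-a_1^2/\mu^2)(1-a_2^2/\mu^2)$, the map $(\mu,\theta_1,\theta_2)\mapsto(a_1,a_2,\kappa)$ is a bijection from $(0,\infty)\times(0,\pi/2)^2$ onto $(0,\infty)^2\times(0,1)$. Its Jacobian is $\mu\Delta$. Polar coordinates therefore give
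$$(C_1C_2)^k\,dx\,dy\,d\mu=\frac{\kappa^{k-1}}{C_1C_2\,\mu\Delta}\,d\hat x\,d\hat y\,da_1\,da_2\,d\kappa . \tag{3}$$

### A. The External and Internal Factors

Given $B,b_I,c_J$, the slacks at a fixed $\mu$ are independent Gaussians with mean $\mu$. The primal ones have variance $C_1^{-2}$ and the dual ones $C_2^{-2}$. They are all positive with probability $\Phi(a_1)^{m-k}\Phi(a_2)^{n-k}$. This is the external factor.

At a fixed $\mu$, the triple $(B,x,y)$ has density $\det(B)^2$ times
$$\varphi(B)\,\varphi(Bx-\mu\mathbf 1)\,\varphi(B^Ty+\mu\mathbf 1). \tag{4}$$
The internal factor $\mathcal I$ is the integral of (4) over $B$. For fixed $x,y$, it is the density at $(\mu\mathbf 1,-\mu\mathbf 1)$ of the Gaussian vector $(Bx-b_I,\ B^Ty-c_J)$. The two halves of this vector have covariances $C_1^{-2}\mathrm{Id}$ and $C_2^{-2}\mathrm{Id}$, and cross-covariance $yx^T$. So only their components along $\hat y$ and $\hat x$ are correlated, with correlation $\kappa$. Hence
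$$\mathcal I=(C_1C_2)^k\varphi(a_1)^k\varphi(a_2)^kM_\kappa(U_1,U_2), \tag{5}$$
where
$$M_\kappa(U_1,U_2)=\omega^{-1/2}e^{-\mathcal E/2},\qquad\mathcal E=\frac{\kappa^2(U_1^2+U_2^2)+2\kappa U_1U_2}{\omega}.$$

For $\nu>0$ let $L_\nu(U)=\int_0^\infty r^{\nu-1}e^{-Ur-r^2/2}dr$. The following known identity (see [8]) separates the primal direction from the dual one.

**Lemma 2.** *For $\nu>0$ and $U_1,U_2\ge0$,*
$$\int_0^1\kappa^{\nu-1}M_\kappa(U_1,U_2)\,d\kappa=\frac{L_\nu(U_1)L_\nu(U_2)}{\Gamma(\nu)}.$$

### B. The Exact Formulas

An *$a$-tilted half-normal* variable has density $\varphi(a+z)/Q(a)$ on $z>0$. Its mean is $\lambda(a)-a$, and its second moment is $\beta(a)^2=1-a(\lambda(a)-a)$. Put $\bar u(a)=(\lambda(a)-a)/\beta(a)$, $\lambda_i=\lambda(a_i)$ and $\beta_i=\beta(a_i)$.

Given $k,a_1,a_2$, we define an expectation $\mathsf E$ in two steps.

1. Draw $\eta,\xi\in\mathbb R^k$ with independent coordinates, $a_1$-tilted for $\eta$ and $a_2$-tilted for $\xi$. Set $\hat y=\eta/|\eta|$ and $\hat x=\xi/|\xi|$.
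2. Draw $\kappa$ with density proportional to $\kappa^{k-1}M_\kappa(U_1,U_2)$. This determines $\mu,x,y$.

For $k\ge2$, define $\mathsf E'$ in the same way but with $\xi_1=0$, and $\mathsf E''$ with $\eta_1=0$.

Given $\mu,x,y$, let $B$ have density proportional to (4). Independently, let $g\sim N(a_1S_1\hat x,\ \mathrm{Id}-S_1^2\hat x\hat x^T)$. Define
$$W_s=\mathbb E\big[\det(B)^2\,|1-g^TB^{-1}\mathbf 1|\big],\qquad W_x=\mathbb E\big[\det(B)^2\,|(B^{-1}\mathbf 1)_1|\big],$$
$$V_s=\frac{W_s}{(k-1)!\,C_2\mu\Delta},\qquad V_x=\frac{W_x}{(k-1)!\,C_2\mu\Delta}.$$
Let $V_s^*,V_x^*$ be the same quantities with $x$ and $y$, and hence the indices $1$ and $2$, exchanged. Finally, put
$$\pi_m(i,a)=\binom miQ(a)^i\Phi(a)^{m-i},\qquad\psi_j(a)=j\lambda(a)\pi_n(j,a).$$
For $1\le j\le n$, $\psi_j$ is the density of the $j$-th largest of $n$ independent standard Gaussians.

**Theorem 2.** *Each term in the sums (2) equals*
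$$\int_0^\infty\!\!\int_0^\infty\pi_m(i,a_1)\,\psi_j(a_2)\,R\;da_2\,da_1, \tag{6}$$
*with $i,j,R$ as follows.*

| term | $(i,j)$ | $R$ |
|---|---|---|
| $\sigma_k$ | $(k+1,k)$ | $\frac{(k+1)\lambda_1}{k\lambda_2}\,\mathsf E V_s$ |
| $\zeta_k$ | $(k,k)$ | $\mathsf E'[\lvert\xi\rvert V_x/S_1]$ |
| $\sigma_k^*$ | $(k,k+1)$ | $\mathsf EV_s^*$ |
| $\zeta_k^*$ | $(k,k)$ | $\frac{\lambda_1}{\lambda_2}\,\mathsf E''[\lvert\eta\rvert V_x^*/S_2]$ |

*Proof.* Consider the slack of a row $i\notin I$, and put $g=A_{iJ}^T$. It vanishes at $\mu$ when $b_i=g^Tx(\mu)-\mu$. This is an affine change of variable from $b_i$ to $\mu$, with Jacobian $|1-g^TB^{-1}\mathbf 1|$. Also, $\varphi(g)\varphi(g^Tx-\mu)$ equals $C_1\varphi(a_1)$ times the density of $g$ used in $W_s$. Substituting $(x,y)$ for $(b_I,c_J)$ at fixed $\mu$, we obtain
$$\sigma_k=\binom mk\binom nk(m-k)\int_{x,y,\mu>0}C_1\varphi(a_1)\Phi(a_1)^{m-k-1}\Phi(a_2)^{n-k}\,\mathcal I\,W_s\,dx\,dy\,d\mu .$$

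For a breakpoint with $x_1=0$, substitute $(\mu,x_2,\dots,x_k,y)$ for $(b_I,c_J)$. By Cramer's rule the Jacobian is $\det(B)^2|(B^{-1}\mathbf 1)_1|$. Hence
$$\zeta_k=\binom mk\binom nk\,k\int\Phi(a_1)^{m-k}\Phi(a_2)^{n-k}\,\mathcal I\,W_x\,dx_2\cdots dx_k\,dy\,d\mu .$$

Now insert (5) and (3). On the face $x_1=0$, formula (3) acquires the extra factor $1/|x|=C_1/S_1$. By Lemma 2, normalizing the density of $\kappa$ leaves the factor $L_k(U_1)L_k(U_2)/(k-1)!$. For any test function $G$, polar coordinates give
$$\int G(\hat x)\,\varphi(a_2)^kL_k(U_2)\,d\hat x=\int_{\xi>0}G(\xi/|\xi|)\prod_{j=1}^k\varphi(a_2+\xi_j)\,d\xi=Q(a_2)^k\,\mathsf EG(\hat x).$$
On the face, the same integral equals $Q(a_2)^k\lambda_2\,\mathsf E'[|\xi|G(\hat x)]$. The integral over $\hat y$ is treated in the same way.

Together with $(m-k)\binom mk=(k+1)\binom m{k+1}$, this proves the first two rows. The other two follow by duality. ∎

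## IV. Evaluating the Upper Bound

It remains to estimate $R$. Put $t=(a_1^2+a_2^2)^{1/2}$, $\tau=t+1/k$, and
$$\Lambda=1+a_1+(1+a_2)\kappa+\frac\omega\tau+\frac{\mu^2}{\tau+t^2}.$$

**Lemma 3.** *The following hold under each of $\mathsf E,\mathsf E',\mathsf E''$, uniformly in $a_1,a_2>0$.*

*(a) For each $p\ge1$, with constants depending only on $p$, the $L^p$ norm of $\Lambda$ is $O(1+a_1)$. The $L^p$ norms of $(1+a_1)|\eta|$ and $(1+a_2)|\xi|$ are $O(\sqrt k)$.*

*(b) For $0<s\le\min(k-\frac14,3)$, the mean of $\kappa^{-s}$ is $O\big((1+a_1)^s(1+a_2)^s\big)$.*

*(c) As $k\to\infty$, the ratios $u_i/\bar u(a_i)$, $|\eta|/(\sqrt k\beta_1)$, $|\xi|/(\sqrt k\beta_2)$ and $\kappa/(\beta_1\beta_2)$ tend to $1$ in probability.*

The next lemma evaluates the determinants. For its first part, put
$$H=\sum_{i=1}^2(C_i^2+a_i^2S_i^2),\qquad\gamma^+=\frac1{k\omega}+\frac{\mu^2}\omega+\prod_{i=1}^2(1+\mu^2S_i^2),\qquad\Upsilon=\frac{\sqrt{\omega\gamma^+(H+H^2)}}{\mu\Delta}.$$
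For its second part, put $w_i=1+\mu^2S_i^2(1-u_i^2)$ and
$$\begin{aligned}\gamma_0&=w_1w_2+\mu^2(S_1C_2u_1-S_2C_1u_2)^2/\omega^2,\\ \gamma_1&=u_1^2+(1-u_1^2)\big[C_2^2w_2+C_1^2S_2^2(a_2u_2+\kappa a_1u_1)^2/\omega^2\big].\end{aligned} \tag{7}$$
Let $\gamma_2$ be $\gamma_1$ with the indices exchanged.

**Lemma 4.** *In the statements on $V_x$, assume $\hat x_1=0$.*

*(a) $V_s\lesssim k^{3/2}\Upsilon$ and $V_x\lesssim k\Upsilon$.*

*(b) If $k\to\infty$ while $\omega$, $u_i$ and $1-u_i$ stay bounded away from $0$, then*
$$V_x=\Big(\frac2\pi+o(1)\Big)k\,\frac{C_1^2\sqrt{\gamma_0\gamma_1}}{\mu\Delta},\qquad V_s=\Big(\frac2\pi+o(1)\Big)k^{3/2}\,\frac{C_1^2\sqrt{\gamma_0\gamma_1}}{\mu\Delta}+O(k\Upsilon).$$
*The same statements hold for $V_s^*,V_x^*$ with the roles of $x$ and $y$ exchanged.*

### A. A Bound on the Integrand

We can afford any power of $1+a_1$ in $R$, but no power of $1+a_2$. From $\omega=C_1^2+C_2^2-C_1^2C_2^2$ and $t^2=\mu^2(C_1^2+C_2^2)$ we get
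$$C_i^2\le\omega,\qquad\Delta\le\omega\le C_1^2+C_2^2,\qquad t^2/2\le\mu^2\omega\le t^2 . \tag{8}$$
The definition of $\Lambda$ then gives
$$\mu\le\sqrt\Lambda\,(1+t),\qquad1/\omega\le2\Lambda(1+\tau/t^2),\qquad1/\mu^2\le2\Lambda\tau/t^2 .$$

We claim that $\mu S_2\lesssim\Lambda^K$. If $a_2<2a_1$, this holds for $\mu$ itself. If $a_2\ge2a_1$, then $C_1\le\frac12$, so $S_2\le2\kappa$ and $\mu S_2\le2\sqrt\Lambda(1+a_1)(1+a_2)\kappa$. This proves the claim.

Next, $a_1^2\tau/t^2\le1+a_1$ implies $a_1^2/\omega\lesssim\Lambda^K$. Consequently
$$H\le2\omega+a_1^2+\omega\mu^2S_2^2\lesssim\Lambda^K\omega,\qquad\gamma^+/\mu^2\lesssim\Lambda^K(1+\tau/t^2).$$

Finally, let $\chi=|a_1^2-a_2^2|/t^2$. Then
$$\Delta^2=(C_1^2-C_2^2)^2+4\kappa^2C_1^2C_2^2=(C_1^2+C_2^2)^2\big(\chi^2+\kappa^2(1-\chi^2)\big),$$
so $\Delta\ge\omega\max(\chi,\kappa)$. Combining these estimates,
$$\Upsilon\lesssim\frac{\Lambda^K(1+\sqrt\tau/t)}{\max(\chi,\kappa)}. \tag{9}$$

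If $a_2\ge2a_1$, the denominator in (9) is at least $3/5$. Otherwise we bound it below by $\kappa$ when $k\ge3$, and by $\sqrt{\chi\kappa}$ when $k\le2$. In $\zeta_k$ and $\zeta_k^*$ we also use $1/S_i\le1/\kappa$. The total power of $1/\kappa$ is then at most $\frac12$ for $k=1$, at most $\frac32$ for $k=2$, and at most $2$ for $k\ge3$.

Apply Hölder's inequality, with exponent $7/6$ on this power, and use Lemma 3(a),(b) and Lemma 4(a). The factor $1+a_2$ arising from $1/S_i$ is cancelled by $|\xi|$ in $\zeta_k$, and by $1/\lambda_2$ in $\zeta_k^*$. Any further power of $1+a_2$ occurs only when $a_2<2a_1$. So in all four rows of Theorem 2,
$$R\lesssim k^{3/2}(1+a_1)^K\Big(1+\frac{\sqrt\tau}t\Big)\cdot\begin{cases}\chi^{-1/2}&\text{if }k\le2\text{ and }a_2<2a_1,\\1&\text{otherwise.}\end{cases} \tag{10}$$
For $k\ge4$, Lemma 3(b) allows $s=3$. The same argument then shows that (10) also holds with $L^{5/4}$ norms in place of the expectations in $R$.

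### B. Summation over the Basis Size

Let $\vartheta(a)=(1+a)^K(1+a^{-3/4})$, so that $\int_0^\infty Q\vartheta<\infty$. Since $t\ge a_1^{3/4}a_2^{1/4}$,
$$\sqrt\tau/t\le a_1^{-1/2}+a_1^{-3/4}(k^2a_2)^{-1/4}.$$
We split the sum of the integrals (6) into three parts.

*The main part: $k\ge3$ and $a_2\ge k^{-2}$.* Here $R\lesssim k^{3/2}\vartheta(a_1)$. The integral of $\psi_j$ is at most $1$, and
$$\sum_k\pi_m(i,a_1)\,k^{3/2}\le\sqrt m\sum_ii\,\pi_m(i,a_1)=m^{3/2}Q(a_1). \tag{11}$$
This part is $O(m^{3/2})$.

*The part $k\ge3$, $a_2<k^{-2}$.* Here $\psi_j\lesssim k$, and $\int_0^{k^{-2}}(k^2a_2)^{-1/4}da_2\lesssim k^{-2}$. The integral over $a_2$ is thus $O(\sqrt k\,\vartheta(a_1))$, and this part is $O(m)$.

*The part $k\le2$.* Here $\psi_j\lesssim1+a_2$, so $\int\psi_j\,(1+a_2^{-1/4})\,da_2\lesssim1$. This handles $a_2\ge2a_1$. For $a_2<2a_1$, use $1+\sqrt\tau/t\lesssim1+1/a_1$ and $\int_0^{2a_1}\chi^{-1/2}da_2\lesssim a_1$. In both cases the integral over $a_2$ is $O(\vartheta(a_1))$. Since $\pi_m(i,a_1)\le mQ(a_1)$ for $i\ge1$, this part is $O(m)$.

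By (2), $\rho(m,n)\lesssim m^{3/2}$ for every $n$. The symmetry of $\rho$ gives the upper bound in Theorem 1.

## V. Deriving the Leading Constant

For $a_1,a_2>0$, evaluate $\mu,C_i,S_i,\Delta$ and (7) at $u_i=\bar u(a_i)$ and $\kappa=\beta_1\beta_2$. Define
$$F(a_1,a_2)=\frac{\sqrt{\gamma_0}}{\lambda_2\mu\Delta}\left[C_1^2\sqrt{\gamma_1}\Big(\lambda_1+\frac{\lambda_2\beta_2}{S_1}\Big)+C_2^2\sqrt{\gamma_2}\Big(\lambda_2+\frac{\lambda_1\beta_1}{S_2}\Big)\right]. \tag{12}$$
Let $\varsigma^2=\beta^2(1-\bar u^2)$ be the variance of the tilted half-normal law. With all functions evaluated at $a$, put
$$F(a,\infty)=\Big(1+\frac\lambda{\sqrt2}\Big)\sqrt{\frac{(1+\varsigma^2)(1+\beta^2+a^2\varsigma^2)}{2\beta^2}} . \tag{13}$$
The constant in Theorem 1 is
$$\Psi(\delta)=\frac1\pi\int_0^\infty Q(a)^{3/2}\,F\big(a,\,Q^{-1}(\delta Q(a))\big)\,da,\qquad Q^{-1}(0)=\infty . \tag{14}$$

*Proof of the limit.* Fix $a_1=a>0$, and let $k\to\infty$ and $a_2\to a^*\in(0,\infty]$. We claim that the four values of $R/k^{3/2}$ converge, and that their limits sum to $\frac2\pi F(a,a^*)$.

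By the $L^{5/4}$ form of (10), it suffices to prove convergence in probability inside the expectations. The error $O(k\Upsilon)$ in Lemma 4(b) contributes only $O(k)$ to $R$. For $a^*<\infty$, the claim follows from Lemma 3(c), Lemma 4(b) and continuity. The four rows of Theorem 2 give the four terms of (12), in order.

Now let $a^*=\infty$. An $a_2$-tilted variable multiplied by $a_2$ tends to the standard exponential law, with all moments. So, in probability, $u_2\to1/\sqrt2$ and $a_2\kappa\to\sqrt2\,\beta(a)$. Since $C_1\le a/a_2\to0$, we have $S_2=\kappa/S_1\to0$. It follows that $\mu/a_2,\ \omega,\ \Delta\to1$ and $\mu S_2\to\sqrt2\,\beta(a)$.

Using $\mu C_1=a$ and $a\bar u+\beta=1/\beta$ in (7), we find that $\gamma_1$ stays bounded, and
$$\frac{\gamma_0}{\mu^2}\to1+\varsigma^2,\qquad\gamma_2\to\frac{1+\beta^2+a^2\varsigma^2}{2\beta^2},\qquad\frac{\lambda_1\beta_1}{\lambda_2S_2}\to\frac{\lambda(a)}{\sqrt2}.$$
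The first two rows vanish in the limit, and the last two give $\frac2\pi F(a,\infty)$. The claim is proved.

Let $m\to\infty$ and $m/n\to\delta\le1$. By Section IV-B, only the main part matters. For fixed $a$, the weights $\pi_m(i,a)\psi_j(a_2)$ describe a binomial count followed by a Gaussian order statistic. Under these weights, $k/m\to Q(a)$ and $Q(a_2)\to\delta Q(a)<\frac12$ in probability. By the claim and bounded convergence, the total contribution at $a$, divided by $m^{3/2}$, tends to
$$\tfrac2\pi\,Q(a)^{3/2}F\big(a,Q^{-1}(\delta Q(a))\big).$$
By (11), it is dominated by a multiple of $Q(a)\vartheta(a)$. Dominated convergence and (2) give the limit (14) and show that it is finite. It is positive because $F>0$. ∎

*Proof of the lower bound.* With probability at least $3/4$, the largest of the numbers $c_j$ and $-b_i$ is positive. Given this, the method pivots if the corresponding column has a positive entry, or the corresponding row has a negative one. This has probability at least $1/2$, so $\rho\ge3/8$.

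Suppose that $\rho(m,n)/m^{3/2}\to0$ along a sequence with $m\le n$. Then $m\to\infty$, and $m/n$ converges along a subsequence. This contradicts $\Psi>0$, and the proof of Theorem 1 is complete. ∎

## VI. Numerical Computations on the Constant $\Psi$

For square programs $a_1=a_2=a$, and the formulas simplify. We have $S_1=S_2=\beta$ and $\mu^2=a/(\lambda-a)$. With $w=1+\mu^2\varsigma^2$,
$$\Psi(1)=\frac2\pi\int_0^\infty Q^{3/2}\,\frac{w}{\mu\beta^2}\sqrt{\bar u^2+(1-\bar u^2)(1-\beta^2)(1+w)}\;da .$$
Coarse quadrature gives $\Psi(1)\approx0.33$ and, from (13), $\Psi(0)\approx0.49$. These decimal values are not used in the proofs. They indicate that taking $n$ arbitrarily much larger than $m$ costs only about one and a half times as many pivots as taking $n=m$.

## VII. Conclusion

The self-dual simplex method makes $\Theta(\min(m,n)^{3/2})$ pivots on average in Smale's model. The combinatorial, internal and external factors combine into two binomial probabilities, and the exponent comes from the determinant that remains. The argument uses the Gaussian law in an essential way. It does not address other entry distributions, or the concentration of $N$ about its mean.

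## VIII. Appendix

### A. Proof of Lemma 2

Integration by parts gives
$$\nu L_\nu=UL_{\nu+1}+L_{\nu+2}. \tag{15}$$
Also $L_\nu'=-L_{\nu+1}$. So $L_\nu(z)$ and $L_\nu(-z)$ are the positive decreasing and increasing solutions of $f''-zf'=\nu f$.

The Ornstein–Uhlenbeck process with this generator has transition density $M_{e^{-T}}(z,-z')$ with respect to $\varphi(z')dz'$. The integral in the lemma is therefore its $\nu$-resolvent kernel at $(U_1,-U_2)$.

We use the Green function formula for one-dimensional diffusions [5, Ch. II]. For $z\ge z'$, it expresses this kernel as $L_\nu(z)L_\nu(-z')$ divided by the constant value of $\varphi$ times the Wronskian of the two solutions. That constant is $2\varphi(0)L_\nu(0)L_{\nu+1}(0)$. Since $L_\nu(0)=2^{\nu/2-1}\Gamma(\nu/2)$, the duplication formula shows that it equals $\Gamma(\nu)$. ∎

### B. Proof of Lemma 3

*The directions.* An $a$-tilted variable multiplied by $1+a$ has density $O(e^{-z/2})$, uniformly in $a\ge0$. This gives the bounds on $|\xi|$ and $|\eta|$ in (a). By Chebyshev's inequality it also gives the assertions on $u_i,|\xi|,|\eta|$ in (c).

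Because this density is bounded, there is an absolute $\epsilon_0>0$ such that $(1+a_2)\mathbf 1^T\xi<\epsilon_0k$ has probability $O(2^{-k})$. On that event, $1/u_2\le\sqrt k$. Off it, $1/u_2\le(1+a_2)|\xi|/(\epsilon_0\sqrt k)$. So each moment of $1/u_2$, and likewise of $1/u_1$, is uniformly bounded.

From now on we condition on the directions.

*Moments of $\kappa$.* By Lemma 2, for $p>-k$,
$$\mathbb E\kappa^p=\frac{\Gamma(k)}{\Gamma(k+p)}\prod_{i=1}^2\frac{L_{k+p}(U_i)}{L_k(U_i)}. \tag{16}$$
The law with density proportional to $r^{\nu-1}e^{-Ur-r^2/2}$ has a decreasing likelihood ratio with respect to two laws: the chi law with $\nu$ degrees of freedom, and the gamma law with shape $\nu$ and rate $U$. It is thus stochastically smaller than both. Hence
$$\frac{L_{\nu+1}}{L_\nu}\le\sqrt\nu,\qquad\frac{L_{k+p}}{L_k}=O_p\bigg(\Big(\frac k{\sqrt k+U}\Big)^p\bigg)\quad(p\ge0). \tag{17}$$
So $\mathbb E\kappa^p=O_p((1+a_2u_2)^{-p})$. Together with the moments of $1/u_2$, this bounds all moments of $(1+a_2)\kappa$.

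By (15) and (17), $L_\nu/L_{\nu+1}\le(U+\sqrt{\nu+1})/\nu$. Apply this three times, starting from $\nu=k-s\ge k/12$, and then use (17) with $p=3-s$. This gives $L_{k-s}/L_k\lesssim((\sqrt k+U)/k)^s$, and (16) proves (b).

*Concentration of $\kappa$.* Put $r_k=L_{k+1}/L_k$, and let $r_k^*$ be the positive root of $r(U+r)=k$. By (15), $r_k(U+r_{k+1})=k$. By Cauchy–Schwarz, $r_k\le r_{k+1}$. Therefore
$$r_{k-1}^*\le r_k\le r_{k+1}\le r_{k+1}^*\le\tfrac{k+1}{k-1}\,r_{k-1}^* .$$
Formula (16) for $p=1,2$ now shows that $k\kappa/(r_k^*(U_1)r_k^*(U_2))\to1$ in $L^2$.

The number $r_k^*(U_i)/\sqrt k$ is the positive root of $r(a_iu_i+r)=1$. It equals $\beta_i$ when $u_i=\bar u(a_i)$, and $|\partial\log r/\partial\log u_i|\le1$. This completes (c).

*The term $\omega/\tau$.* The variable $T=-\log\kappa$ has density proportional to $e^{-kT}\omega^{-1/2}e^{-\mathcal E/2}$, and $\omega$ increases with $T$. Also
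$$0\le\mathcal E\le\frac{(U_1+U_2)^2}{2\sinh T}\le\frac{kt^2}T .$$
Compare the integral of the density over $[z\tau,\infty)$ with its integral over $[\tau,2\tau]$. Since $k\tau\ge1$, for $z\ge3$ we get
$$\mathbb P(T>z\tau)\le\frac{e^{-(z-5/2)k\tau}}{k\tau}\le e^{-(z-3)}.$$
As $\omega\le2T$, all moments of $\omega/\tau$ are bounded.

*The term $\mu^2/(\tau+t^2)$.* Put $\epsilon=1/(k\tau)<1$. Since $\mathcal E$ is quadratic in $(U_1,U_2)$, Lemma 2 and the bound $-L_k'/L_k\le\sqrt k$ give
$$\mathbb Ee^{\epsilon\mathcal E/2}=\prod_{i=1}^2\frac{L_k(\sqrt{1-\epsilon}\,U_i)}{L_k(U_i)}\le e^{\epsilon\sqrt k(U_1+U_2)}\le e^2 .$$
By (8), $\mu^2\le t^2/\omega$. This is at most $2t^2$ if $\kappa\le\frac12$. Otherwise it is at most $4\tau(\epsilon\mathcal E)/\min(u_1,u_2)^2$. This completes (a). ∎

### C. Proof of Lemma 4

Put $\ell=k-1$. Choose orthonormal frames beginning with $\hat y$ on the row side and with $\hat x$ on the column side. In these frames write $\mathbf 1=(v,f)$ and $\mathbf 1=(v',f')$, respectively, so that $v=\sqrt k\,u_1$ and $v'=\sqrt k\,u_2$. Write
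$$B=\begin{pmatrix}\alpha&q^T\\p&G\end{pmatrix}.$$
Completing the square in (4) shows that the four blocks are independent, $G$ is a standard Gaussian $\ell\times\ell$ matrix, and
$$p\sim N(a_1S_1f,\ C_1^2\mathrm{Id}),\qquad q\sim N(-a_2S_2f',\ C_2^2\mathrm{Id}),$$
$$\alpha\sim N\Big(\frac{S_1C_2^2U_1-S_2C_1^2U_2}\omega,\ \frac{C_1^2C_2^2}\omega\Big).$$

Let $D=\det B$ and $D_e=D\,e^TB^{-1}\mathbf 1$. By Cramer's rule, $D_e$ is obtained by replacing the column of $B$ in direction $e$ by $\mathbf 1$. For a unit vector $e\perp\hat x$, put $q_e=q-(q^Te)e$. Then
$$\begin{aligned}\mathbb E_GD^2&=\ell!\,\big(\alpha^2+|p|^2|q|^2/\ell\big),\\ \mathbb E_GD_{\hat x}^2&=\ell!\,\big(v^2+|f|^2|q|^2/\ell\big),\\ \mathbb E_GD_e^2&=(\ell-1)!\,\big(|\alpha f-vp|^2+|q_e|^2|p\wedge f|^2/(\ell-1)\big).\end{aligned} \tag{18}$$
Terms with a zero denominator are omitted, and the last line is absent for $\ell=0$.

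To verify (18), rotate $q$, or $q_e$, onto a coordinate axis and expand along the first row. The two resulting terms are orthogonal, because one is odd in a Gaussian column on which the other does not depend. Then use that $j$ standard Gaussian columns, appended to fixed columns to form a square matrix, multiply the expected squared volume by $j!$.

*Part (a).* By (18) and $\Delta\le\omega$,
$$\mathbb ED^2\lesssim\ell!\,kC_1^2C_2^2\gamma^+ .$$
Moreover, $\mathbb E\alpha^2$, $\mathbb E|p|^2$ and $\mathbb E|q|^2$ are $O(kH)$, and $v^2+|f|^2=k$. Hence
$$\mathbb ED^2,\ \mathbb ED_e^2\lesssim\ell!\,k(H+H^2),\qquad\mathbb ED_{\hat x}^2\lesssim\ell!\,k(1+H).$$

We have $W_x=\mathbb E|DD_e|$, where $e$ is the first coordinate vector. For $W_s$, write $g=g_0\hat x+|g_\perp|e$. Here $\mathbb Eg_0^2\le H$, $\mathbb E|g_\perp|^2=\ell$, and $e$ is uniform on the unit sphere of $\hat x^\perp$. Then
$$W_s=\mathbb E\big|D\,(D-g_0D_{\hat x}-|g_\perp|D_e)\big| .$$
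Cauchy–Schwarz and $C_1\le\sqrt\omega$ prove (a). They also show that the terms $D$ and $g_0D_{\hat x}$ contribute $O(k\Upsilon)$ to $V_s$.

*Part (b).* Since $\mathbb E|g_\perp|\sim\sqrt k$, it suffices to show, for both choices of $e$, that
$$\mathbb E|DD_e|\sim\frac2\pi\,\ell!\,k\,C_1^2C_2\sqrt{\gamma_0\gamma_1}. \tag{19}$$

For both choices, $\mathbb E(q^Te)^2=O(1/k)\,\mathbb E|q|^2$. For the coordinate vector, this uses $f'^Te=1$ and $|f'|^2=k(1-u_2^2)$. Also
$$\mathbb E\alpha-va_1S_1=-S_2C_1^2(U_2+\kappa U_1)/\omega .$$
Taking expectations in (18) therefore gives
$$\mathbb ED^2\sim\ell!\,kC_1^2C_2^2\gamma_0,\qquad\mathbb ED_e^2\sim\ell!\,kC_1^2\gamma_1 . \tag{20}$$

A Gaussian vector $X$ satisfies $\operatorname{Var}|X|^2\le4\|\operatorname{Cov}X\|\,\mathbb E|X|^2$. Apply this to $p$, $q$ and $p\wedge f$. Apply it also to $\alpha f-vp$, whose covariance has norm at most $2kC_1^2$ and whose mean square is at least $k\ell u_1^2C_1^2$. Finally, $\operatorname{Var}\alpha=O(1/k)\,\mathbb ED^2/\ell!$. It follows that
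$$\mathbb E_GD^2/\mathbb ED^2\to1,\qquad\mathbb E_GD_e^2/\mathbb ED_e^2\to1 \tag{21}$$
in probability. These variables are nonnegative with mean one, so the convergence also holds in $L^1$.

Now condition on $\alpha,p,q,e$, and choose the column frame to contain $e$ and $q_e/|q_e|$. The other $\ell-2$ columns have top entry zero. Their lower parts span a volume $\mathcal V$, and their orthogonal complement in $\mathbb R^\ell$ is a uniform plane independent of $\mathcal V$.

Let $\Pi:\mathbb R^\ell\to\mathbb R^2$ give coordinates in a uniformly chosen orthonormal frame of this plane. The two distinguished columns of $G$ project to independent standard Gaussians $z,z'\in\mathbb R^2$. Up to sign,
$$\begin{aligned}D/\mathcal V&=\alpha\,z'\wedge z-|q_e|\,\Pi p\wedge z+(q^Te)\,\Pi p\wedge z',\\ D_e/\mathcal V&=z'\wedge\Pi(\alpha f-vp)-|q_e|\,\Pi p\wedge\Pi f .\end{aligned}$$
In each line the summands are orthogonal in $L^2$. Dropping the last summand of the first line therefore causes a relative $L^2$ error of at most $|q^Te|/|q|$.

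Next replace $\Pi$ by $\Sigma\Pi$, where $\Sigma=(YY^T/\ell)^{1/2}$ and $Y$ is an independent standard Gaussian $2\times\ell$ matrix. The new matrix has independent $N(0,1/\ell)$ entries. Since $\Sigma\to\mathrm{Id}$ in $L^4$, each summand changes by a relative $L^2$ error of $o(1)$, uniformly in the conditioning.

After these two changes the expressions are $h\wedge z$ and $h\wedge h'$, where
$$h=\alpha z'-|q_e|\,\Sigma\Pi p,\qquad h'=\Sigma\Pi(f-vp/\alpha).$$
The two coordinates of $(h,h')$ are independent copies of a centered Gaussian pair, and $z$ is independent of them. Subtracting a multiple of $h$ from $h'$ does not change $h\wedge h'$, so we may take $h'$ independent of $h$. Given $h$, the two wedge products are then independent centered Gaussians with standard deviations proportional to $|h|$. The mean of their absolute product is thus $2/\pi$ times the product of their $L^2$ norms. We conclude that
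$$\mathbb E_G|DD_e|=\Big(\frac2\pi+o(1)+O\Big(\frac{|q^Te|}{|q|}\Big)\Big)\sqrt{\mathbb E_GD^2\;\mathbb E_GD_e^2}.$$
The ratio $|q^Te|/|q|$ is bounded and tends to $0$ in probability. Taking expectations and using (21) and (20) proves (19). ∎
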